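\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathpazo,fullpage}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\om}{\omega}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\nz}[1]{\|#1\|_{\Z}}
\DeclareMathOperator{\spn}{span}

\title{\textsc{The Optimal Smoothness for Recurrence of Birkhoff Integrals of Toral Quasi-Periodic Rotations and Applications}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exact smoothness that makes the Birkhoff integrals of a linear flow on $\T^n$ recurrent, with no Diophantine condition on the frequency. Let
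\[
s_n=\max_{1\le\gamma\le2}\,(2-\gamma)(1+\gamma+\dots+\gamma^{n-2}).
\]
If a real observable has zero mean and H\"older--Zygmund regularity $s>s_n$, then for every non-resonant frequency and every initial phase its integral along the orbit comes arbitrarily close to zero at arbitrarily large times. For $s\le s_n$ this is false. The threshold equals $n-1$ for $n\le4$, but $s_n\sim 2^n/(en)$ as $n\to\infty$. This settles the question of smoothness in the recurrence problem of Poincar\'e and Kozlov, for which the known sufficient condition was $\exp(20n^3)$ derivatives. Above the same threshold we prove a second-order Denjoy--Koksma theorem, valid for all non-resonant frequencies. As applications, we treat discrete Birkhoff sums and the stability of quasi-periodic linear equations.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T^n=\R^n/\Z^n$, $n\ge2$, and let $\om\in\R^n$ be non-resonant, that is, $k\cdot\om\ne0$ for all $k\in\Z^n\setminus\{0\}$. For a continuous function $f:\T^n\to\R$ with zero mean we consider the \emph{Birkhoff integral}
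\begin{equation}\label{eq:I}
I_f(t,\theta)=\int_0^t f(\theta+\tau\om)\,d\tau,\qquad t\in\R,\ \theta\in\T^n .
\end{equation}
Unique ergodicity gives $I_f=o(t)$. When $\om$ is Diophantine, Tu, Zhang and Zhu \cite{TZZ} obtained quantitative bounds of Denjoy--Koksma type for \eqref{eq:I} in the Besov scale. In particular, $I_f$ is bounded once the regularity of $f$ exceeds the Diophantine index of $\om$.

The classical Denjoy--Koksma inequality, however, needs no arithmetic hypothesis. It is natural to ask what survives in higher dimension for \emph{every} frequency and \emph{every} phase. No rate of convergence does. The basic remaining candidate is \emph{recurrence}:
\begin{equation}\label{eq:rec}
\liminf_{t\to+\infty}|I_f(t,\theta)|=0 .
\end{equation}
The first goal of this paper is to determine exactly how smooth $f$ must be for \eqref{eq:rec} to hold for all $\om$ and $\theta$. The second is to find a form of the Denjoy--Koksma inequality that holds, uniformly in the phase, for all non-resonant frequencies in every dimension. The two questions turn out to have the same threshold.

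\subsection{Literature}

Poincar\'e \cite{Poincare} showed that \eqref{eq:rec} can fail for continuous $f$: the integral may tend to infinity. By Atkinson's theorem \cite{Atkinson}, the phases at which it fails form a null set. Kozlov \cite{Kozlov} proved \eqref{eq:rec} at every phase for $n=2$ and $f\in C^2$, and conjectured that it holds for all $n$ when $f$ is smooth enough. For $n=2$ the smoothness was lowered by Sidorov \cite{Sidorov}. In that dimension one has the Denjoy--Koksma inequality \cite[Chapter VI.3]{Herman}. Yoccoz \cite[Appendix 1]{Yoccoz} showed that this inequality has no direct counterpart with three frequencies, even for analytic observables.

Kozlov's conjecture was proved by Moshchevitin for $n=3$ \cite{M95}, by Konyagin for odd $f$ at $\theta=0$ \cite{Konyagin}, and by Moshchevitin in general \cite{M98}. The general theorem requires $\exp(20n^3)$ derivatives; see the survey \cite{M10}. To our knowledge this bound has not been improved, and the optimal smoothness was not known for any $n\ge3$.

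In the other direction, Poincar\'e's lacunary series gives counterexamples of finite smoothness \cite{M10}. Their regularity is expressed through Diophantine exponents in \cite{M23}, and series of the same kind give the lower bounds in \cite{TZZ}.

\subsection{Setting and preliminary}

We write $e(x)=e^{2\pi ix}$, $\nz{x}=\operatorname{dist}(x,\Z)$ and $d=n-1$. For $s>0$, let $\cC^s(\T^n)=B^s_{\infty,\infty}(\T^n)$ be the H\"older--Zygmund space. It coincides with $C^{m,\alpha}$ for $s=m+\alpha$, $0<\alpha<1$, and contains $C^s$ when $s$ is an integer. All observables are real valued. The critical exponent is
\begin{equation}\label{eq:sn}
s_n=\max_{1\le\gamma\le2}\,(2-\gamma)(1+\gamma+\dots+\gamma^{n-2}).
\end{equation}
The maximum is attained at $\gamma=1$ if and only if $n\le4$. Elementary calculus gives
\[
s_2=1,\quad s_3=2,\quad s_4=3,\quad s_5\approx4.33,\quad s_6\approx6.61,\qquad s_n\sim\frac{2^n}{en}\quad(n\to\infty).
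\]

\subsection{Main results}

Our first result gives recurrence above $s_n$. It shows, moreover, that the future of the integral sees its whole range.

\begin{thm}[Recurrence]\label{thm:rec}
Let $n\ge2$, $s>s_n$, and let $f\in\cC^s(\T^n)$ have zero mean. For every non-resonant $\om\in\R^n$ and every $\theta\in\T^n$,
\begin{equation}\label{eq:range}
\liminf_{t\to+\infty}I_f(t,\theta)=\inf_{t\in\R}I_f(t,\theta),\qquad
\limsup_{t\to+\infty}I_f(t,\theta)=\sup_{t\in\R}I_f(t,\theta).
\end{equation}
In particular \eqref{eq:rec} holds. If $f(\theta)\neq0$, then $I_f(\cdot,\theta)$ changes sign at arbitrarily large times.
\end{thm}

In general the times in \eqref{eq:rec} depend on $\theta$ and $f$. The difference between the forward and the backward integral behaves better.

\begin{thm}[Second-order Denjoy--Koksma]\label{thm:DK}
Let $n\ge2$, $s>s_n$, and let $\om\in\R^n$ be non-resonant. There exist $t_l\to+\infty$ and $\varepsilon_l\to0$, depending only on $\om$ and $s$, such that $t_l\om\to0$ in $\T^n$ and
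\begin{equation}\label{eq:DK}
\sup_{\theta\in\T^n}\left|\int_0^{t_l}f(\theta+\tau\om)\,d\tau-\int_{-t_l}^0f(\theta+\tau\om)\,d\tau\right|\le\varepsilon_l\|f\|_{\cC^s}
\end{equation}
for all $f\in\cC^s(\T^n)$ with zero mean.
\end{thm}

For odd $f$, \eqref{eq:DK} gives $I_f(t_l,0)\to0$, which is Konyagin's theorem under the condition $s>s_n$. Both theorems fail at $s=s_n$.

\begin{thm}[Sharpness]\label{thm:sharp}
For each $n\ge2$ there is a non-resonant $\om\in\R^n$ with the following properties.
\begin{itemize}
\item[(i)] \emph{(critical)} There is an odd $f\in\cC^{s_n}(\T^n)$ with $\liminf_{t\to+\infty}I_f(t,0)>0$.
\item[(ii)] \emph{(subcritical)} For each $0<s<s_n$ there is an odd $f\in\cC^s(\T^n)$ with $I_f(t,0)\to+\infty$ as $t\to+\infty$.
\end{itemize}
\end{thm}

Thus \emph{recurrence holds for all frequencies, all phases and all zero-mean $f\in\cC^s(\T^n)$ if and only if $s>s_n$}. For example, with six frequencies $C^7$ is enough and $C^6$ is not.

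Theorem \ref{thm:sharp} combines two known devices. One is Poincar\'e's series, as in \cite{M23}. The other is a frequency vector of the ``regular'' type of parametric geometry of numbers \cite{SS,Roy}, which is also extremal in the inequality of Marnat and Moshchevitin \cite{MM}. The main contribution of this paper is Theorems \ref{thm:rec} and \ref{thm:DK}, which show that nothing does better than this example.

Here is the origin of \eqref{eq:sn}, in logarithmic scale. Suppose that returns have been prevented up to time $e^\sigma$. A Fourier mode of size $e^x$ can prevent them up to time $e^{\sigma+p}$ only if $p\le\sigma-sx$. We attach to such a mode the interval of scales $[x,x+p]$. A sumset argument shows that these intervals cover the axis of scales at most $d$ times on average (Lemma \ref{lem:cost}). If $\sigma+p=\gamma\sigma$, then
\[
\frac{x+p}{x}\ge1+\frac{s(\gamma-1)}{2-\gamma}.
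\]
The right side exceeds $\gamma^d$ for all $\gamma\in(1,2)$ when $s>s_n$, so the supply of scales runs out. This accounts for the quadratic part of the integral. The linear part is handled by a positivity argument (Proposition \ref{prop:key}).

\begin{rmk}
For a general $f$ we do not claim that $I_f(t,\theta)$ and $t\om$ return to $0$ at the same times. We also do not treat spaces of regularity exactly $s_n$ that are smaller than $\cC^{s_n}$, such as $C^2(\T^3)$.
\end{rmk}

\subsection{Applications}

The first application concerns discrete time.

\begin{cor}[Discrete analogue]\label{cor:discrete}
Let $d\ge1$ and $s>s_{d+1}$. Let $\alpha\in\R^d$ be such that $(\alpha,1)$ is non-resonant, and let $f\in\cC^s(\T^d)$ have zero mean. Then for every $x\in\T^d$,
\begin{equation}\label{eq:discrete}
\liminf_{m\to\infty}\sum_{l=0}^{m-1}f(x+l\alpha)\le0\le\limsup_{m\to\infty}\sum_{l=0}^{m-1}f(x+l\alpha).
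\end{equation}
For each $0<s\le s_{d+1}$ there are $\alpha$ and $f$ as above for which \eqref{eq:discrete} fails at $x=0$.
\end{cor}

The second concerns linear equations. With almost periodic coefficients, asymptotic stability need not be uniform \cite{CM}. For quasi-periodic scalar equations this is decided by the smoothness.

\begin{cor}[Stability]\label{cor:stab}
Let $\om\in\R^n$ be non-resonant, $\theta\in\T^n$, and $a\in\cC^s(\T^n)$ with $s>s_n$. The solutions of $\dot u=a(\theta+t\om)u$ tend to $0$ as $t\to+\infty$ if and only if $\int_{\T^n}a<0$, and then they do so exponentially, uniformly in $\theta$. For $0<s<s_n$ there is such an equation with $a\in\cC^s(\T^n)$ and $\int_{\T^n}a=0$ whose solutions all tend to $0$.
\end{cor}

\subsection*{Organization of the Paper}
Section \ref{sec:prelim} collects lemmas on lattices and trigonometric polynomials. Theorems \ref{thm:rec} and \ref{thm:DK} are proved in Section \ref{sec:rec}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}. The corollaries are proved in Section \ref{sec:app}.

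\section{Preliminaries}\label{sec:prelim}

After rescaling time we may assume $|\om|=1$, where $|\cdot|$ is the Euclidean norm. We do so in Sections \ref{sec:prelim} and \ref{sec:rec}.

\subsection{Diophantine approximations}

The small divisors of the modes in a ball fall into at most $n$ clusters.

\begin{lem}\label{lem:cluster}
Let $N\ge1$ be an integer and $E\ge n\cdot n!$. Let $\cJ$ be the set of $j\in\Z$ for which some $k\in\Z^n$ satisfies
\[
0<|k|\le E^N,\qquad E^{-j-2}\le|k\cdot\om|\le E^{-j}.
\]
Then $\#\cJ\le n(nN+4)$.
\end{lem}

\begin{proof}
Among the integer vectors with $0<|k|\le E^N$, choose $k_1,\dots,k_n$ so that $k_l$ minimizes $|k\cdot\om|$ outside $V_{l-1}=\spn(k_1,\dots,k_{l-1})$. Let $k\in V_l\setminus V_{l-1}$ be such a vector. By Cramer's rule its coordinates in $k_1,\dots,k_l$ are at most $n!E^{nN}$ in absolute value. Hence
\[
|k_l\cdot\om|\le|k\cdot\om|\le E^{nN+1}|k_l\cdot\om|.
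\]
So each $l$ accounts for at most $nN+4$ values of $j$.
\end{proof}

\begin{lem}[Reduced basis]\label{lem:basis}
There is $C_n\ge1$ such that, for every norm $\|\cdot\|$ on $\R^n$, the lattice $\Z^n$ has a basis $e_1,\dots,e_n$ with
\[
\sum_l|c_l|\,\|e_l\|\le C_n\Big\|\sum_lc_le_l\Big\|\qquad\text{for all }c\in\R^n.
\]
\end{lem}

\begin{proof}
By John's theorem we may assume that the norm is Euclidean. Every Euclidean lattice has a basis for which the product of the lengths is at most $C(n)$ times the covolume \cite{Cassels}. For such a basis, the distance from $e_l$ to the span of the others is at least $\|e_l\|/C(n)$, which gives the claim.
\end{proof}

We also use the large sieve inequality \cite{Montgomery}. If $\nz{\phi_i-\phi_{i'}}\ge\delta$ for $i\ne i'$, where $0<\delta\le\frac12$, then
\begin{equation}\label{eq:sieve}
\sum_i\Big|\sum_{|a|\le R}c_ae(a\phi_i)\Big|^2\le(2R+1+\delta^{-1})\sum_{|a|\le R}|c_a|^2 .
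\end{equation}

\subsection{Function spaces and Bernstein inequalities}

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. For $K\ge1$ let $S_K$ be the Fourier multiplier with symbol $\chi(|k|/K)$. Then $S_1f=\int f$. Summing the Littlewood--Paley blocks of $f$ gives the standard bound
\begin{equation}\label{eq:jackson}
\|f-S_Kf\|_\infty\le C_*K^{-s}\|f\|_{\cC^s},\qquad C_*=C_*(n,s).
\end{equation}

\begin{lem}\label{lem:bern}
Let $g$ be a trigonometric polynomial on $\T^n$ with spectrum $\Sigma$, and let $\delta>0$. With a constant $C$ depending only on $\chi$, the following hold.
\begin{itemize}
\item[(i)] $\|g(\cdot+y)-g\|_\infty\le C\max_{k\in\Sigma}\nz{k\cdot y}\,\|g\|_\infty$ for all $y\in\T^n$.
\item[(ii)] The multiplier with symbol $\chi(|k\cdot\om|/\delta)$ has norm at most $C$ on $C(\T^n)$.
\item[(iii)] If $|k\cdot\om|\ge\delta$ on $\Sigma$, then $g=\om\cdot\nabla G$, where $G$ has spectrum $\Sigma$ and $\|G\|_\infty\le C\delta^{-1}\|g\|_\infty$.
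\end{itemize}
\end{lem}

\begin{proof}
(i) Let $\phi$ be the maximum. We may assume $0<\phi<\frac1{10}$. Let $\psi$ be the $1$-periodic function equal to $(e(x)-1)\chi(|x|/2\phi)$ on $[-\frac12,\frac12]$. Then $|\widehat\psi(l)|\le C\phi^2\min\{1,(l\phi)^{-2}\}$, so $\sum_l|\widehat\psi(l)|\le C\phi$. Since $\psi(k\cdot y)=e(k\cdot y)-1$ on $\Sigma$, we have $g(\cdot+y)-g=\sum_l\widehat\psi(l)\,g(\cdot+ly)$.

(ii), (iii) The functions $\chi(|\lambda|)$ and $(1-\chi(|\lambda|))/(2\pi i\lambda)$ belong to $H^1(\R)$. Hence they are Fourier transforms of $L^1(\R)$ kernels. Rescale these kernels by $\delta$ and convolve with them along the flow.
\end{proof}

\section{Recurrence of the Birkhoff integral}\label{sec:rec}

Throughout this section $s>s_n$, so in particular $s>1$. There are two parameters. The integer $N$ will be fixed in terms of $n$ and $s$. The number $E$ is a power of $2$, and is taken large after everything else has been fixed. We put
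\[
\mu=E^{-sN}.
\]

\subsection{A gauge for the failure of additivity}

Let $\cB$ be the set of pairs $B=(a,j)\in\{1,\dots,N\}\times\Z$ for which some $k\in\Z^n$ satisfies $0<|k|\le E^a$ and $E^{-j-2}\le|k\cdot\om|\le E^{-j}$. We call these pairs \emph{boxes}. By Lemma \ref{lem:cluster} and $|\om|=1$,
\begin{equation}\label{eq:boxes}
\#\cB\le Nn(nN+4),\qquad j\in\cJ\ \text{ and }\ j\ge-a-2\quad\text{for all }(a,j)\in\cB .
\end{equation}
For $B=(a,j)\in\cB$ define a norm, a weight and a phase function by
\[
\|k\|_B=\max\{E^{-a}|k|,\,E^j|k\cdot\om|\},\qquad A_B=E^{j-sa+s+2},\qquad
\phi_B(t)=\max_{k\in\Z^n,\ \|k\|_B\le1}\nz{t\,k\cdot\om}.
\]
Our gauge is
\[
q(t)=\Big(\sum_{B\in\cB}A_B\,\phi_B(t)^2\Big)^{1/2}.
\]
It is bounded, even and subadditive, and $q(0)=0$. Since $\phi_B(t)\le\min\{1,|t|E^{-j}\}$,
\begin{equation}\label{eq:qbound}
\frac{q(t)^2}{t}\le E^2\sum_{(a,j)\in\cB}\min\Big\{\frac{E^j}{t},\frac{t}{E^j}\Big\}\qquad(t>0).
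\end{equation}

\begin{lem}\label{lem:defect}
Let $E$ be large in terms of $n$ and $s$. Let $f$ have zero mean and $\|f\|_{\cC^s}\le1$, and put $F=S_{E^N}f$. Then for all $\theta\in\T^n$ and $t,t'\in\R$,
\[
|I_F(t+t',\theta)-I_F(t,\theta)-I_F(t',\theta)|\le q(t)q(t').
\]
\end{lem}

\begin{proof}
Let $\Pi_j$ be the multiplier with symbol $\chi(E^j|k\cdot\om|)$. For $1\le a\le N$ and $j\in\Z$ put
\[
f_{a,j}=(\Pi_j-\Pi_{j+1})(S_{E^a}-S_{E^{a-1}})f .
\]
The spectrum of $f_{a,j}$ lies in $\{|k|\le E^a,\ \frac12E^{-j-1}\le|k\cdot\om|\le E^{-j}\}$. So $f_{a,j}=0$ unless $(a,j)\in\cB$, and $F=\sum_{B\in\cB}f_B$. By \eqref{eq:jackson} and Lemma \ref{lem:bern}(ii), (iii), we have $f_B=\om\cdot\nabla g_B$ with
\[
\|g_B\|_\infty\le CE^{j+1}E^{-s(a-1)}=CA_B/E .
\]
The quantity to be estimated is
\[
\sum_B\big[g_B(\theta+t\om+t'\om)-g_B(\theta+t\om)-g_B(\theta+t'\om)+g_B(\theta)\big].
\]
Two applications of Lemma \ref{lem:bern}(i) bound it by $CE^{-1}\sum_BA_B\phi_B(t)\phi_B(t')$. The Cauchy--Schwarz inequality finishes the proof.
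\end{proof}

\subsection{Two counting lemmas}

To make $q$ small we will use the pigeonhole principle on finitely many phases $t\,k_\nu\cdot\om$. The next lemma assigns a cost $P_\nu$ to each phase, taking into account the integer relations among the $k_\nu$. It also shows that large costs force a large sumset.

\begin{lem}\label{lem:cost}
Let $k_1,\dots,k_M\in\Z^n\setminus\{0\}$, $\kappa_\nu>0$ and $\rho_\nu\in(0,1)$. Assume that the numbers $H_\nu=\kappa_\nu/\rho_\nu$ satisfy $H_1\ge\dots\ge H_M$. Then there are numbers $0<P_\nu\le1/\rho_\nu$ with the following properties.
\begin{itemize}
\item[(i)] Let $\cS\subset\R$ satisfy $\nz{(t-t')k_l\cdot\om}\le\rho_l$ for all $t,t'\in\cS$ and all $l<\nu$. Then $\cS$ can be split into at most $8P_\nu$ parts, on each of which the same inequality holds for $l=\nu$.
\item[(ii)] Let $\vartheta=1/(10M)$ and $H>0$. The set
\[
\Sigma(H)=\Big\{\sum_\nu c_\nu k_\nu:\ c_\nu\in\Z,\ 0\le c_\nu\le\vartheta\min\{H,H_\nu\}/\kappa_\nu\Big\}
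\]
satisfies
\[
\#\Sigma(H)\ge(\vartheta/4)^M\prod_{\nu=1}^M\max\big\{1,\min\{P_\nu,H/\kappa_\nu\}\big\}.
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $\cR_\nu$ be the set of integers $r$ with $|r|\le1/\rho_\nu$ for which there is a relation
\[
rk_\nu=\sum_{l<\nu}c_lk_l,\qquad c_l\in\Z,\qquad\sum_{l<\nu}|c_l|\rho_l\le\tfrac1{10}.
\]
It contains $0$. We define $P_\nu=1/(\rho_\nu\,\#\cR_\nu)$.

\medskip\noindent
{\it (i).} Fix $t_0\in\cS$ and put $\phi(t)=(t-t_0)k_\nu\cdot\om$. For $t\in\cS$ and $r\in\cR_\nu$ we have $\nz{r\phi(t)}\le\frac1{10}$. Therefore
\[
\Big|\sum_{r\in\cR_\nu}e(r\phi(t))\Big|\ge\cos(\pi/5)\,\#\cR_\nu .
\]
Take a maximal family of points of $\cS$ whose values $\phi(t)$ are $\rho_\nu/2$-separated modulo $1$. By \eqref{eq:sieve} it has at most $5P_\nu/\cos^2(\pi/5)\le8P_\nu$ members. Assign each $t\in\cS$ to a member whose value is within $\rho_\nu/2$ of $\phi(t)$. This is the required splitting.

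\medskip\noindent
{\it (ii).} Let $\Sigma_\nu$ be the set of sums that use only the first $\nu$ terms, with $\Sigma_0=\{0\}$. Put $H'=\min\{H,H_\nu\}$ and
\[
\cR'=\{r\in\Z:\ |r|\le\vartheta H'/\kappa_\nu,\ rk_\nu\in\Sigma_{\nu-1}-\Sigma_{\nu-1}\}.
\]
An element of $\Sigma_\nu$ has at most $\#\cR'$ representations as $\xi+c_\nu k_\nu$ with $\xi\in\Sigma_{\nu-1}$. Hence
\begin{equation}\label{eq:ratio}
\frac{\#\Sigma_\nu}{\#\Sigma_{\nu-1}}\ge\max\Big\{1,\ \frac{\vartheta H'}{\kappa_\nu\,\#\cR'}\Big\}.
\end{equation}
If $\#\cR'=1$, the second entry equals $\vartheta\min\{H/\kappa_\nu,1/\rho_\nu\}$, which is at least $\vartheta\min\{H/\kappa_\nu,P_\nu\}$.

Suppose now that $\#\cR'\ge2$, and let $L=\lfloor H_\nu/H'\rfloor\ge H_\nu/(2H')$. For $l\le\nu$ we have
\[
L\min\{H,H_l\}\le H_l .
\]
This is clear if $L=1$. If $L\geq2$, then $H=H'$ and $LH\le H_\nu\le H_l$. It follows that the $L$-fold sumset $\cR'+\dots+\cR'$ is contained in $\cR_\nu$. In $\Z$ this sumset has at least $L(\#\cR'-1)+1\ge L\,\#\cR'/2$ elements. So $\#\cR'\le4\,\#\cR_\nu\,H'/H_\nu$, and the second entry in \eqref{eq:ratio} is at least $\vartheta P_\nu/4$. Multiplying over $\nu$ gives (ii).
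\end{proof}

The value of $s_n$ enters through the following lemma only.

\begin{lem}\label{lem:log}
There is $\Gamma=\Gamma(n,s)$ with the following property. Suppose that the numbers $x_\nu,p_\nu\ge0$, $1\le\nu\le M$, satisfy
\begin{align}
p_\nu+sx_\nu&\le s+7+\sum_{l<\nu}p_l&&\text{for all }\nu,\label{eq:cap}\\
\sum_\nu\min\{p_\nu,(h-x_\nu)_+\}&\le dh+5&&\text{for all }h\ge0.\label{eq:budget}
\end{align}
Then $\sum_\nu p_\nu\le\Gamma$.
\end{lem}

\begin{proof}
The function $(\gamma^{D}-1)/(\gamma-1)$ extends continuously to $(\gamma,D)\in[1,2]\times[1,\infty)$. Since $s>s_n$, there is therefore $D>d$ such that
\begin{equation}\label{eq:D}
1+\frac{s(\gamma-1)}{2-\gamma}\ge\gamma^{D}\qquad\text{for all }\gamma\in[1,2).
\end{equation}
Put $y_\nu=x_\nu+1$, $Z_\nu=2s+7+\sum_{l\le\nu}p_l$ and $\gamma_\nu=Z_\nu/Z_{\nu-1}$. By \eqref{eq:cap} we have $p_\nu+sy_\nu\le Z_{\nu-1}$. Hence $\gamma_\nu\in[1,2)$ and $y_\nu\le(2-\gamma_\nu)Z_{\nu-1}/s$, while $p_\nu=(\gamma_\nu-1)Z_{\nu-1}$. By \eqref{eq:D},
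\begin{equation}\label{eq:lower}
\sum_\nu\log\Big(1+\frac{p_\nu}{y_\nu}\Big)\ge D\sum_\nu\log\gamma_\nu=D\log\frac{Z_M}{Z_0}.
\end{equation}
On the other hand, for $y\ge1$ and $p\ge0$,
\[
\log\Big(1+\frac py\Big)=\int_1^\infty\min\{p,(h-y)_+\}\,\frac{dh}{h^2}.
\]
So by \eqref{eq:budget} the left side of \eqref{eq:lower} is at most
\[
\int_1^\infty\min\{dh+5,\,Z_M\}\,\frac{dh}{h^2}\le d\log Z_M+6 .
\]
Thus $(D-d)\log Z_M\le6+D\log(2s+7)$.
\end{proof}

\subsection{The key proposition}

From now on we fix $N$ so that $sN-3>\Gamma$.

\begin{prop}\label{prop:key}
Let $c\in(0,1)$ and $T_0,C_0\ge1$. If $E$ is large enough, there is no function $J:\R\to\R$ such that
\begin{itemize}
\item[(a)] $|J(t+t')-J(t)-J(t')|\le q(t)q(t')$ for all $t,t'\in\R$;
\item[(b)] $J(t)\ge\mu t$ and $J(t)+q(t)^2\ge c$ for all $t\ge T_0$;
\item[(c)] $\limsup_{t\to+\infty}J(t)/t\le C_0\mu$.
\end{itemize}
\end{prop}

\begin{proof}
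Suppose that $J$ exists, and let $E\ge2T_0$. Below, $C_N$ denotes constants that depend only on $n$, $s$, $N$ and $c$. In particular they do not depend on $E$, on $J$ or on the index $i$. For integers $i\ge1$ define
\[
m_i=\inf_{t\ge E^i}\big(J(t)+q(t)^2\big),\qquad \beta_i=\log_E\frac{E^i}{m_i}.
\]
The sequence $m_i$ is nondecreasing and $m_i\ge c$. Since $q$ is bounded, (c) gives
\begin{equation}\label{eq:betaend}
\beta_i\ge sN-1\qquad\text{for all large }i .
\end{equation}
We will construct numbers $x_\nu,p_\nu$ as in Lemma \ref{lem:log} with $\sum_\nu p_\nu\ge sN-3$.

\medskip\noindent
\underline{\it Step 1. Consequences of positivity.}
Let $0\le v\le E^i/2$ and $w\ge E^i$. Then $w-v\ge T_0$, so $J(w-v)\ge0$. By (a) and the subadditivity of $q$,
\[
J(w)\ge J(v)-q(v)\big(q(v)+q(w)\big)\ge J(v)-2q(v)^2-q(w)^2 .
\]
Therefore
\begin{equation}\label{eq:mono}
m_i\ge J(v)-2q(v)^2\qquad\text{for }0\le v\le E^i/2 .
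\end{equation}

\noindent{\it Claim 1. Let $\cS$ lie in an interval of length $E^{i+1}$, and assume $q(t-t')^2\le m_i/8$ for all $t,t'\in\cS$. Then $\cS$ is covered by at most $12m_{i+1}/m_i$ intervals of length $E^i$.}

\smallskip
Let $t_0<\dots<t_L$, with $L\ge1$, be points of $\cS$ in one half of the interval, with gaps at least $E^i$. By the definition of $m_i$ we have $J(t_{l+1}-t_l)\ge\frac78m_i$. By (a),
\[
J(t_{l+1}-t_0)\ge J(t_l-t_0)+\tfrac34m_i .
\]
Also $J(0)=0$, so $J(t_L-t_0)\ge\frac34Lm_i$. Now \eqref{eq:mono} gives $m_{i+1}\ge\frac12Lm_i$. Hence a maximal $E^i$-separated subset of $\cS$ in either half has at most $3m_{i+1}/m_i$ points. This proves Claim 1.

\smallskip
Claim 1 loses a constant, so we can use it only a bounded number of times. The next claim covers the remaining time scales. Put $\ell=\lceil sN\rceil+3$.

\smallskip
\noindent{\it Claim 2. If $1\le i<i'$ and $\cJ\cap(i-\ell,i'+\ell)=\emptyset$, then $E^{i'-i}\le4m_{i'}/m_i$.}

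\smallskip
Write $T=E^i$ and $T'=E^{i'}$. By \eqref{eq:boxes} and \eqref{eq:qbound}, for large $E$,
\[
\frac{q(t)^2}t\le\frac\mu{100}\Big(\frac Tt+\frac t{T'}\Big)\qquad\text{for }T\le t\le T'.
\]
By (a), $|J(2t)/(2t)-J(t)/t|\le q(t)^2/(2t)$. Sum this over $t=T,2T,\dots,T'/4$. With $b=J(T)/T\ge\mu$, we get $J(T'/2)/(T'/2)\ge b-\mu/50$. Hence \eqref{eq:mono} gives $m_{i'}\ge0.47\,bT'$. Since $m_i\le J(T)+q(T)^2\le1.02\,bT$, Claim 2 follows.

\medskip\noindent
\underline{\it Step 2. Choice of the phases.}
For $B=(a,j)\in\cB$, let $i_B$ be the least $i\ge1$ such that
\[
A_BE^{2(i+1-j)}\ge m_i/E .
\]
It exists because $m_i=O(E^i)$ as $i\to\infty$. It is the first time scale at which the box $B$ can matter. Put
\[
\rho_B=\Big(\frac{m_{i_B}}{EA_B}\Big)^{1/2}.
\]
By the minimality of $i_B$ and the monotonicity of $m_i$,
\begin{equation}\label{eq:dormant}
E^{i+1-j}\le\Big(\frac{m_i}{EA_B}\Big)^{1/2}\le\rho_B\qquad\text{for }1\le i<i_B .
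\end{equation}
At $i=i_B$ we have instead $\rho_B\le E^{i_B+1-j}$. Hence
\begin{equation}\label{eq:awake}
\frac1{\rho_B}=\rho_B\,\frac{EA_B}{m_{i_B}}\le E^{\beta_{i_B}-sa+s+4}.
\end{equation}
Finally, $m_{i_B}\ge c$, $j\ge-a-2$ and $s>1$ give
\begin{equation}\label{eq:slab}
\Big(\frac{E^{-j}}{\rho_B}\Big)^2\le\frac{E^{-j-sa+s+3}}c\le\frac{E^6}c\le E^8 .
\end{equation}

For each $B$ take a basis of $\Z^n$ given by Lemma \ref{lem:basis} for the norm $\|\cdot\|_B$. To each basis vector $k$ for which $\lambda=\|k\|_B$ satisfies $\lambda\le C_n$ and $\lambda\rho_B<1$, we associate the triple
\[
(k,\kappa,\rho)=(k,\ \lambda E^a,\ \lambda\rho_B).
\]
List the triples from all boxes as $(k_\nu,\kappa_\nu,\rho_\nu)$, $1\le\nu\le M$, with $\kappa_\nu/\rho_\nu$ nonincreasing. Then $M\le C_N$. Write $i_\nu=i_B$ when the $\nu$-th triple comes from $B$. By construction,
\begin{equation}\label{eq:triple}
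1\le|k_\nu|\le\kappa_\nu,\qquad |k_\nu\cdot\om|\le\rho_\nu\,E^{-j}/\rho_B .
\end{equation}
Moreover, Lemma \ref{lem:basis} shows that
\begin{equation}\label{eq:generate}
\nz{t\,k_\nu\cdot\om}\le\rho_\nu\ \text{ for all triples from }B\quad\Longrightarrow\quad\phi_B(t)\le C_n\rho_B .
\end{equation}
Indeed, a basis vector with $\lambda>C_n$ does not occur in the expansion of an integer vector of norm at most $1$. For a basis vector with $\lambda\rho_B\ge1$, the bound $\nz{t\,k\cdot\om}\le\lambda\rho_B$ is automatic.

Let $P_\nu$ be given by Lemma \ref{lem:cost}, and put
\[
x_\nu=\log_E\kappa_\nu\ge0,\qquad p_\nu=\log_E\max\{1,P_\nu\}\ge0 .
\]

\medskip\noindent
\underline{\it Step 3. The pigeonhole estimate.}
We claim that for large $E$,
\begin{equation}\label{eq:pay}
\beta_i\le2+\sum_{\nu:\ i_\nu<i}p_\nu\qquad\text{for all }i\ge1 .
\end{equation}
For $i=1$ this follows from $m_1\ge c$. Let $i\ge2$. We split $[0,E^i]$ into \emph{cells} $\cS$ such that
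\begin{equation}\label{eq:cell}
\nz{(t-t')k_\nu\cdot\om}\le\rho_\nu\qquad\text{for all }t,t'\in\cS\text{ and all }\nu .
\end{equation}
To do so, treat $\nu=1,\dots,M$ in turn. If $i_\nu\ge i$, the inequality holds on all of $[0,E^i]$, by \eqref{eq:triple} and by \eqref{eq:dormant} with $i-1$ in place of $i$. If $i_\nu<i$, split each current part by Lemma \ref{lem:cost}(i). The number of cells is at most
\begin{equation}\label{eq:ncells}
8^M\prod_{\nu:\ i_\nu<i}E^{p_\nu}.
\end{equation}

We now bound the size of a cell $\cS$. Let $1\le l<i$, and let $t,t'\in\cS$ with $|t-t'|\le E^{l+1}$. If $i_B\le l$, then \eqref{eq:generate} and \eqref{eq:cell} give $A_B\phi_B(t-t')^2\le C_n^2m_l/E$. If $i_B>l$, then $\phi_B(t-t')\le E^{l+1-j}$, and \eqref{eq:dormant} gives $A_B\phi_B(t-t')^2\le m_l/E$. Summing over the boxes, we get
\[
q(t-t')^2\le C_Nm_l/E\le m_l/8 .
\]
So Claim 1 applies to the part of $\cS$ in any interval of length $E^{l+1}$.

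Call $l\in\{1,\dots,i-1\}$ \emph{active} if $\cJ$ meets $(l-\ell,l+1+\ell)$. By Lemma \ref{lem:cluster} there are at most $C_N$ active indices. The others form at most $C_N$ runs of consecutive integers. Start from the interval $[0,E^i]$ and go down through the scales.
\begin{itemize}
\item At an active index $l$, use Claim 1 to replace each interval of length $E^{l+1}$ by at most $12m_{l+1}/m_l$ intervals of length $E^l$.
\item Along a run $l,\dots,l'-1$, cut each interval of length $E^{l'}$ into intervals of length $E^l$. By Claim 2 there are at most $4m_{l'}/m_l$ of them.
\end{itemize}
The ratios telescope, so $\cS$ is covered by at most $C_Nm_i/m_1$ intervals of length $E$. The cells cover $[0,E^i]$, and $m_1\ge c$. With \eqref{eq:ncells} this gives
\[
E^i\le C_N\,E\,m_i\prod_{\nu:\ i_\nu<i}E^{p_\nu},
\]
which proves \eqref{eq:pay} once $E\ge C_N$.

\medskip\noindent
\underline{\it Step 4. Conclusion.}
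Let $h\ge0$ and apply Lemma \ref{lem:cost}(ii) with $H=E^h$. By \eqref{eq:slab} and \eqref{eq:triple}, every $k\in\Sigma(H)$ satisfies
\[
|k|\le E^h,\qquad|k\cdot\om|\le E^4 .
\]
Some coordinate of $\om$ has absolute value at least $n^{-1/2}$. Choosing the other $d$ coordinates of $k$ first, we see that there are at most $C(n)E^{dh+4}$ such integer vectors. Since $M\le C_N$, taking logarithms gives \eqref{eq:budget} for large $E$.

Next, let the $\nu$-th triple come from $B=(a,j)$, so that $x_\nu=a+\log_E\lambda$ with $\lambda\le C_n$. By \eqref{eq:awake},
\[
p_\nu\le\log_E\frac1{\lambda\rho_B}\le\beta_{i_\nu}-sx_\nu+(s-1)\log_E\lambda+s+4\le\beta_{i_\nu}-sx_\nu+s+5 .
\]
Renumber the triples so that $i_\nu$ is nondecreasing; this does not affect \eqref{eq:budget}. Then the last inequality and \eqref{eq:pay} give \eqref{eq:cap}.

Lemma \ref{lem:log} now yields $\sum_\nu p_\nu\le\Gamma$. But \eqref{eq:betaend} and \eqref{eq:pay} give $\sum_\nu p_\nu\ge sN-3>\Gamma$, a contradiction.
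\end{proof}

\subsection{Proof of Theorems \ref{thm:rec} and \ref{thm:DK}}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
We may assume $\|f\|_{\cC^s}\le1$. We first show that
\begin{equation}\label{eq:onesided}
\liminf_{t\to+\infty}I_f(t,\theta)\le0\qquad\text{for every }\theta\in\T^n .
\end{equation}
Otherwise there are $\theta$, $c\in(0,1)$ and $T_0\ge1$ with $I_f(t,\theta)\ge c$ for $t\ge T_0$. Let $F=S_{E^N}f$ and
\[
J(t)=I_F(t,\theta)+(C_*+1)\mu t .
\]
Lemma \ref{lem:defect} gives condition (a) of Proposition \ref{prop:key}. By \eqref{eq:jackson} we have $J(t)\ge I_f(t,\theta)+\mu t$ for $t\ge0$, which gives (b). The function $I_F$ is bounded, since $F$ is a trigonometric polynomial with zero mean. So (c) holds with $C_0=C_*+1$. For large $E$ this contradicts Proposition \ref{prop:key}, and \eqref{eq:onesided} is proved.

For $t_0\in\R$ we have $I_f(t_0+t,\theta)=I_f(t_0,\theta)+I_f(t,\theta+t_0\om)$. Applying \eqref{eq:onesided} at the phase $\theta+t_0\om$ gives $\liminf_{t\to+\infty}I_f(t,\theta)\le I_f(t_0,\theta)$. This is the first identity in \eqref{eq:range}. The second follows on replacing $f$ by $-f$.

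Since $I_f(0,\theta)=0$ and $I_f$ is continuous, \eqref{eq:range} implies \eqref{eq:rec}. If $f(\theta)\ne0$, then $I_f(\cdot,\theta)$ takes both signs near $t=0$, and the last assertion follows from \eqref{eq:range} as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:DK}]
Let
\[
\Delta(t)=\max_{1\le l\le n}\nz{t\om_l}^2+\sup_{f,\theta}|I_f(t,\theta)+I_f(-t,\theta)|,
\]
where $f$ ranges over the functions with zero mean and $\|f\|_{\cC^s}\le1$. We must show that $\liminf_{t\to+\infty}\Delta(t)=0$.

For large $E$ the box $B=(1,0)$ belongs to $\cB$. It has $A_B=E^2$, and the standard basis vectors satisfy $\|k\|_B\le1$. So the first term of $\Delta(t)$ is at most $q(t)^2$. By Lemma \ref{lem:defect} with $t'=-t$ and by \eqref{eq:jackson}, the second is at most $q(t)^2+2C_*\mu t$ for $t\ge0$.

Suppose that $\Delta(t)\ge2c>0$ for all $t\ge T_0$. Then the linear function $J(t)=(C_*+1)\mu t$ satisfies (a), (b) and (c) for all large $E$. This contradicts Proposition \ref{prop:key}.
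\end{proof}

\section{Proof of Theorem \ref{thm2:examples-title}}\label{sec:sharp}
\makeatletter\def\@currentlabel{1.3}\makeatother\label{thm2:examples-title}

Let $\gamma\in[1,2)$ attain the maximum in \eqref{eq:sn}, and put $S=1+\gamma+\dots+\gamma^{d-1}$. Thus $s_n=(2-\gamma)S$. Let $\Lambda$ be a large constant depending on $n$, and define
\[
K_0=\dots=K_d=1,\qquad K_{j+1}=\Lambda K_j^\gamma\quad(j\ge d).
\]
We write $u\asymp v$ if $u/v$ lies between two positive constants that depend only on $n$.

\begin{lem}\label{lem:omega}
There are a non-resonant $\om\in\R^n$ and vectors $k_j\in\Z^n$ such that, for $j\ge d$,
\[
|k_j|\asymp K_j,\qquad\delta_j:=k_j\cdot\om\asymp\frac1{K_{j+1}\cdots K_{j+d}} .
\]
\end{lem}

\begin{proof}
Let $k_0,\dots,k_d$ be the standard basis. Suppose that $k_j,\dots,k_{j+d}$ is a basis of $\Z^n$ and that $K_i/2\le|k_i|\le2K_i$ for $i\le j+d$. Choose $w\in\spn(k_{j+1},\dots,k_{j+d})$ orthogonal to $k_{j+2},\dots,k_{j+d}$, with $|w|=K_{j+d+1}$. Round its coordinates in $k_{j+1},\dots,k_{j+d}$ to integers, and add $k_j$. This gives a vector $k_{j+d+1}$ such that $k_{j+1},\dots,k_{j+d+1}$ is a basis of $\Z^n$ and
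\[
|k_{j+d+1}-w|\le2nK_{j+d}\le\frac{2n}\Lambda K_{j+d+1}.
\]
For large $\Lambda$ the induction continues. Moreover, any $d$ consecutive vectors are pairwise orthogonal up to angles $O(1/\Lambda)$.

Define $v_j\in\Z^n$ by $v_j\cdot k=\det(k,k_{j+1},\dots,k_{j+d})$. Then
\[
|v_j|\asymp K_{j+1}\cdots K_{j+d},\qquad|v_j\cdot k_j|=1 .
\]
Let $u_j=\pm v_j/|v_j|$, with signs chosen so that $u_j\cdot u_{j+1}\ge0$. Both $u_j$ and $u_{j+1}$ lie in the plane orthogonal to $k_{j+2},\dots,k_{j+d}$. The projection $k'$ of $k_{j+1}$ to this plane satisfies
\[
|k'|\asymp K_{j+1},\qquad k'\cdot u_j=0,\qquad|k'\cdot u_{j+1}|=1/|v_{j+1}| .
\]
Hence $|u_{j+1}-u_j|\asymp1/(K_{j+1}|v_{j+1}|)$. So $u_j$ converges to a unit vector $\om$, and for $j\ge d$,
\begin{equation}\label{eq:conv}
|\om-u_j|\le\frac{C(n)}{K_{j+1}|v_j|}.
\end{equation}
We have $|k_j\cdot u_j|=1/|v_j|$ and $|k_j\cdot(\om-u_j)|\le C(n)/(\Lambda|v_j|)$. Thus $|k_j\cdot\om|\asymp1/|v_j|$. We change the sign of $k_j$ if necessary.

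Finally, let $k\in\Z^n$ satisfy $k\cdot\om=0$. By \eqref{eq:conv} the integers $k\cdot v_j$ tend to $0$. So $k\in\spn(k_{j+1},\dots,k_{j+d})$ for all large $j$. Since any $d+1$ consecutive vectors are independent, induction on $i$ gives $k\in\spn(k_{j+i+1},\dots,k_{j+d})$ for $0\le i\le d$. For $i=d$ this says that $k=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
For $0<s\le s_n$ let
\[
f(\theta)=\sum_{j>d}K_j^{-s}\sin(2\pi k_j\cdot\theta).
\]
This function is odd. Each dyadic annulus contains a bounded number of the $k_j$, so $f\in\cC^s(\T^n)$. We have
\[
I_f(t,0)=\sum_{j>d}K_j^{-s}\,\frac{1-\cos(2\pi\delta_jt)}{2\pi\delta_j},
\]
and every term is nonnegative. For large $\Lambda$ the sequence $\delta_j$ decreases to $0$. So each large $t$ lies in an interval $[1/(2\delta_{j-1}),1/(2\delta_j)]$, and there $1-\cos(2\pi\delta_jt)\ge8\delta_j^2t^2$. Up to constants depending on $n$ and $\Lambda$, the numbers $\delta_{j-1}$ and $\delta_j$ equal $K_j^{-S}$ and $K_j^{-\gamma S}$. Keeping only the $j$-th term, we get
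\[
I_f(t,0)\ge\frac{K_j^{-s}\delta_j}{\pi\delta_{j-1}^2}\ge cK_j^{(2-\gamma)S-s}=cK_j^{s_n-s},
\]
with $c>0$ independent of $j$. This proves (i) and (ii).
\end{proof}

Since $I_f(-t,0)=I_f(t,0)$ for odd $f$, the same example shows that \eqref{eq:DK} fails for $s\le s_n$.

\section{Application: Birkhoff sums and linear equations}\label{sec:app}

\begin{proof}[Proof of Corollary \ref{cor:discrete}]
Let $\om=(\alpha,1)$. Choose $\psi\in C_c^\infty(0,1)$ with $\psi\ge0$ and $\int\psi=1$. Define a function on $\T^{d+1}$ by
\[
F(x,y)=f(x-y\alpha)\psi(y),\qquad0\le y<1 .
\]
It belongs to $\cC^s(\T^{d+1})$ and has zero mean. For $m\le t\le m+1$, the number $I_F(t,(x,0))$ is a convex combination of the Birkhoff sums of $f$ of lengths $m$ and $m+1$. So \eqref{eq:discrete} follows from Theorem \ref{thm:rec}.

For the converse, take $\om$ and an observable $F$ from Theorem \ref{thm:sharp}, with $n=d+1$. After rescaling time, and reflecting the last coordinate if necessary, we may assume $\om=(\alpha,1)$. The function
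\[
f(x)=\int_0^1F(x+y\alpha,y)\,dy
\]
belongs to $\cC^s(\T^d)$ and has zero mean. Its Birkhoff sum of length $m$ at $x=0$ equals $I_F(m,0)$, so \eqref{eq:discrete} fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stab}]
Let $\bar a=\int_{\T^n}a$. The solutions are
\[
u(t)=u(0)\exp\big(\bar at+I_{a-\bar a}(t,\theta)\big).
\]
If $\bar a<0$, unique ergodicity gives exponential decay, uniformly in $\theta$. If $\bar a\ge0$, Theorem \ref{thm:rec} gives $\limsup_{t\to+\infty}|u(t)|\ge|u(0)|$. For $s<s_n$, take $\theta=0$ and $a=-f$, with $\om$ and $f$ from Theorem \ref{thm:sharp}(ii).
\end{proof}

\end{document}
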